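\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newcommand\Ex{{\mathbf E}}
\newcommand\Prob{{\mathbf P}}
\newcommand\R{{\mathbb R}}
\newcommand\Normal{{\mathcal N}}
\newcommand\dto{\overset{d}{\to}}
\newcommand\one{{\bf 1}}
\newcommand\eps{\varepsilon}
\newcommand\ph{\varphi}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Global spectrum fluctuations for Gaussian beta ensembles: the optimal Sobolev regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every $\beta>0$, the Sobolev spaces $H^s(\R)$ on which linear statistics of Gaussian beta ensembles satisfy the central limit theorem. The necessary and sufficient condition is $s\ge 1/2$ for $\beta<4$, $s>1/2$ for $\beta=4$, and $s\ge 1-2/\beta$ for $\beta>4$. Test functions need not vanish near the spectral edges, and the limit theorem also holds when $\beta$ varies with the matrix size $n$ in a bounded range, with $n\beta\to\infty$.
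\end{abstract}

\section{Introduction}

The Gaussian beta ensemble with parameter $\beta>0$ is the law on $\R^n$ with density
\begin{equation}\label{density}
\frac1{Z_{n,\beta}}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\, e^{-\frac{n\beta}4(\lambda_1^2+\cdots+\lambda_n^2)}.
\end{equation}
For a test function $f$, let $S_n(f)=\sum_jf(\lambda_j)$ and $\bar S_n(f)=S_n(f)-\Ex[S_n(f)]$. For fixed $\beta$ and smooth $f$, Johansson \cite{Jo} proved that
\begin{equation}\label{CLT}
\sqrt\beta\,\bar S_n(f)\dto\Normal(0,\sigma_f^2),
\end{equation}
where
\[
\sigma_f^2=\frac1{2\pi^2}\int_{-2}^2\int_{-2}^2\Big(\frac{f(x)-f(y)}{x-y}\Big)^2\frac{4-xy}{\sqrt{4-x^2}\sqrt{4-y^2}}\,dx\,dy.
\]
Trinh \cite[Theorem 1.1]{Tr} showed that \eqref{CLT} holds whenever $n\to\infty$ with $n\beta\to\infty$, provided that $f$ has a continuous derivative of polynomial growth.

The variance $\sigma_f^2$ is finite exactly when $f$ agrees on $[-2,2]$ with a function in $H^{1/2}(\R)$. Johansson \cite[Remark 2.5]{Jo} conjectured that no more regularity is needed. For $\beta=2$ and bounded $f$, results at this regularity are in \cite{SW,Ko}. Landon and Sosoe \cite{LS} reached $H^{1/2+\eps}$ in the bulk for Wigner matrices with smooth entry distribution. The closest result for \eqref{density} is due to Zhang \cite{Zh}, who obtained \eqref{CLT} at regularity $H^{1/2+\eps}$ for fixed $\beta\le2$. For circular ensembles, Gorbunov \cite{Go} showed that $H^{1/2}$ suffices when $\beta\le2$. Lambert \cite[Remark 1.3]{La}, using \cite{JM}, had found an obstruction at $\beta=4$ and conjectured that $\beta\le2$ is the exact range in the circular case.

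The purpose of this paper is to find the exact Sobolev exponent for \eqref{density}, for all $\beta$. Put
\[
s(\beta)=\max\Big\{\frac12,\,1-\frac2\beta\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $\beta_*>0$, $\beta_*\ne4$, and let $s=s(\beta_*)$.
\begin{itemize}
\item[\rm(i)] There is a constant $C=C(\beta_*)$ such that for $\beta\le\beta_*$ and $n\beta\ge2$,
\[
\beta\Var[S_n(f)]\le C\|f\|_{H^s}^2,\qquad f\in H^s(\R).
\]
\item[\rm(ii)] Let $f\colon\R\to\R$ agree with a function in $H^s(\R)$ on a neighborhood of $[-2,2]$, and let $\int f^2e^{-Kx^2}dx<\infty$ for some $K$. Then \eqref{CLT} holds as $n\to\infty$ with $n\beta\to\infty$ and $\beta\le\beta_*$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:sharp}
Fix $\beta>0$. Assume that $0\le s<s(\beta)$, or that $\beta=4$ and $s=1/2$. Then there is $f\in H^s(\R)$, supported in $[-3/2,3/2]$, for which the sequence $\{\bar S_n(f)\}$ is not tight.
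\end{theorem}

For $\beta=4$, Theorem~\ref{thm:main} with $\beta_*$ slightly larger than $4$ covers every $s>1/2$. The two theorems therefore decide every pair $(\beta,s)$. In particular, the regularity conjectured by Johansson suffices if and only if $\beta<4$. One version of the preprint \cite{Zh} states the $H^{1/2+\eps}$ result for all $\beta>0$; by Theorem~\ref{thm:sharp}, that statement fails for $\beta>4$.

We briefly describe the method. As in \cite{Tr}, we compare the empirical distribution with a spectral measure, which we obtain by giving the eigenvalues independent gamma weights (cf.~\cite{DE}). The joint moments of its Stieltjes transform at two points satisfy, for each finite $n$, an exact linear system of differential equations in the spectral parameter. This system shows that correlations decay with exponent $4/\beta$, uniformly up to the edges. The decay is integrable precisely when $\beta<4$. An integration by parts then converts it into a variance bound with no logarithmic loss.

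A related system for the Sine-$\beta$ process was found by Qu and Valk\'o \cite{QV}. Assiotis \cite{As} used it to prove the predicted exponent $4/\beta$ for the pair correlation of that process when $\beta>2$. The two corrections that we apply in Section~\ref{sec:decay} have the same form as his.

Section 2 collects local estimates. Section 3 derives and analyzes the differential equations, and Section 4 turns the outcome into variance bounds. The two theorems are proved in Section 5, and Section 6 records what remains open.

\section{Local estimates}

We may assume that $\beta_*>3$. Set
\[
\theta=\beta/2,\quad \tau=1/\theta,\quad N=n\theta\ge1,\quad \mu=4/\beta_*,\quad \alpha=\max\{1-\mu,0\}.
\]
Thus $0<\mu<4/3$, $\mu\ne1$, $2\tau\ge\mu$ and $\alpha=2s(\beta_*)-1$. The constants $c,C>0$, and those implied by $\lesssim$ and $\asymp$, may depend on $\beta_*$ and on fixed parameters such as orders of moments. They do not depend on $n$ or $\beta$. For complex variables, $\Cov(X,Y)=\Ex[X\bar Y]-\Ex[X]\Ex[\bar Y]$.

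Let $\gamma_1,\dots,\gamma_n$ be independent gamma variables with parameters $(\theta,1)$, independent of $\lambda$. Define
\[
m(z)=\frac1n\sum_j\frac1{z-\lambda_j},\qquad g(z)=\frac1N\sum_j\frac{\gamma_j}{z-\lambda_j},
\]
so that $\Ex[g|\lambda]=m$. Let $\Delta=\sqrt{z^2-4}$, with $\Delta\sim z$ at infinity. Then $a=(z-\Delta)/2$ is the Stieltjes transform of the semicircle distribution, and $1/a-a=\Delta$. For $z=x+i\eta$ with $\eta\ge0$, we use the scales
\[
\kappa=|z^2-4|+N^{-2/3},\quad \ph=\sqrt\kappa,\quad \ell=\frac1{N\ph},\quad t=\frac\kappa\ell\ge1,\quad h=\frac\eta\ell,
\]
and $h_+=\max\{h,1\}$, $h_-=\min\{h,1\}$. At a second point $w=y+i\eta_w$ they carry the subscript $w$.

Fix an arbitrary $K\ge3$. We call $z$ \emph{admissible} if $0<\eta\le K$ and $|x|\le2+K\eta$, and \emph{regular} if in addition $h\ge1/K$. At admissible points $\Im(1/a)\asymp|\Delta|$. At regular points $|\Delta|\asymp\ph$ and $\eta\gtrsim1/N$. Since $K$ is arbitrary, estimates at regular points hold on discs of radius $\eta/2$ around them, and may be differentiated by Cauchy's formula.

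The first lemma follows the method of \cite{BMP}; see also \cite{DLP} for small $\beta$.

\begin{lemma}\label{lem:local}
At regular points, for every $k$,
\[
\|m-a\|_{L^k}\lesssim\ph/h,\qquad\|g-a\|_{L^k}\lesssim\ph/\sqrt h.
\]
\end{lemma}

\begin{proof}
Let $x_j=(z-\lambda_j)^{-1}$ and $P=m^2-zm+1=(m-a)(m-1/a)$. Integration by parts in \eqref{density} gives
\[
-Nn\,\Ex[YP]=\Ex\Big[(1-\theta)Y\sum_jx_j^2+\sum_jx_j\partial_{\lambda_j}Y\Big].
\]
Take $Y=P^{k-1}\bar P^k$, and put $V=|2m-z|\le|\Delta|+2|P|^{1/2}$. Since $\sum|x_j|^2=n|\Im m|/\eta\le nV/\eta$ and $n\gtrsim N$,
\[
\Ex[|P|^{2k}]\lesssim\frac{\Ex[|P|^{2k-1}V]}{N\eta}+\frac{\Ex[|P|^{2k-2}V^2]}{(N\eta)^2}.
\]
Hence $\|P\|_{L^{2k}}\lesssim\|V\|_{L^{2k}}/(N\eta)$, which implies $\|P\|_{L^{2k}}\lesssim\ph^2/h$. The first bound follows from $|m-1/a|\ge\Im(1/a)$.

Given $\lambda$, the real and imaginary parts of $g-m$ are centered, and their cumulants of order $k\ge2$ are $O(|\Im m|(N\eta)^{1-k})$. This gives the second bound.
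\end{proof}

Let $\rho$ be the one-point intensity, that is, $\Ex[S_n(f)]=\int f\rho$.

\begin{lemma}\label{lem:rho}
For $x\in\R$, we have $\rho(x)\lesssim n\ph(x)\exp\big(-cN|x|^{1/2}(|x|-2)_+^{3/2}\big)$.
\end{lemma}

\begin{proof}
Integrating out $n-1$ particles, we write $\rho(x)=C_ne^{-Nx^2/2}\Ex[|\Pi(x)|^\beta]$ with a random polynomial $\Pi$ of degree $n-1$. Put
\[
W(\zeta)=C_n\Ex\big[|\zeta^n\Pi(\zeta+1/\zeta)e^{-n(1+\zeta^2)/2}|^\beta\big],\qquad U(\zeta)=\frac{W(\zeta)}{|1+N^{-1/3}-\zeta^2|}.
\]
Then $U$ is subharmonic on $|\zeta|^2<1+N^{-1/3}$, and $W(e^{i\vartheta})=\rho(2\cos\vartheta)$. Moreover,
\[
\rho(\pm2\cosh v)=W(\pm e^{-v})e^{-N(\sinh2v-2v)}.
\]
By the maximum principle, it suffices to show that $M=\max_{|\zeta|=1}U\lesssim n$.

Let the maximum be attained at $\zeta_0$. Evaluate $\ph$ and $\ell$ at $x_0=2\Re\zeta_0$, and put $d=c/(N\ph^2)\le cN^{-1/3}$ with $c$ small. For $\zeta=e^{-v+i\vartheta}$ within $2d$ of $\zeta_0$,
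\[
W(1/\bar\zeta)=W(\zeta)e^{4Nv-2N\sinh(2v)\cos2\vartheta}\asymp W(\zeta).
\]
Apply the mean value inequality on the disc of radius $d$ about $\zeta_0$, reflect its outer part into the unit disc, and bound $U$ there by its Poisson integral. This yields
\[
M\lesssim\int U(e^{i\vartheta})\frac{d}{d^2+|e^{i\vartheta}-\zeta_0|^2}\,d\vartheta.
\]
The set where $|e^{i\vartheta}-\zeta_0|>Ld$ or $|\sin\vartheta|<d/L$ contributes $O(M/L)$, which is absorbed for a large constant $L$. On the remaining set, $|\sin\vartheta|\gtrsim\ph$ and $|2\cos\vartheta-x_0|\lesssim\ell$. By Lemma~\ref{lem:local},
\[
M\lesssim\frac1{d\ph^2}\int_{|x-x_0|\le C\ell}\rho(x)\,dx\lesssim Nn\ell\,|\Im\Ex[m(x_0+i\ell)]|\lesssim n.\qedhere
\]
\end{proof}

The next inequality belongs to the theory of Lorentzian polynomials \cite{ALOV}, which Zhang \cite{Zh} brought to this problem. We prove it by the descent argument of \cite{Op}.

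\begin{lemma}\label{lem:poisson}
If $\beta\le2$, then $\Var[S_n(f)]\le\int|f|^2\rho$.
\end{lemma}

\begin{proof}
We show by induction on $n\ge2$ that $\Cov(f(\lambda_1),f(\lambda_2))\le0$ for bounded real $f$, with the Gaussian weight replaced by any a.e.\ positive weight having all moments.

For $n=2$, the kernel $|x-y|^\beta$ is conditionally negative definite. So the quadratic form $\Ex[f(\lambda_1)f(\lambda_2)]$ has at most one positive direction. It is positive on constants, and hence nonpositive on centered functions.

For $n\ge3$, consider the self-adjoint Markov operator $Tf(\lambda_1)=\Ex[f(\lambda_2)|\lambda_1]$. Conditioning on $\lambda_3$ and using the induction hypothesis gives $T\le T^2$. Thus the spectrum of $T$ lies in $[-1,0]\cup\{1\}$. Only constants satisfy $Tf=f$, so $T\le0$ on centered functions.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\beta\ge2$, $k\ge1$ and $G_k(z)=N\eta^{k+1}g^{(k)}(z)$. If $z,w$ are admissible, $h,h_w\le1$ and $|x-y|\ge10(\ell+\ell_w)$, then
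\[
|\Cov(G_k(z),G_k(w))|\lesssim(hh_w)^{k-1}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\xi(\lambda)=\ell\chi((\lambda-x)/\ell)$, $\zeta=x+i\ell$ and $\mathcal M=1+\sum_j\ell^2|\zeta-\lambda_j|^{-2}$. Define $\xi_w$ and $\mathcal M_w$ likewise. For small real $v_1,v_2$, substitute $\lambda_j\mapsto\lambda_j+v_1\xi(\lambda_j)+v_2\xi_w(\lambda_j)$ in
\[
\Ex\big[g'(z+v_1\ell)\overline{g'(w+v_2\ell_w)}\big].
\]
This multiplies the density by a factor $e^{E(v_1,v_2)}$ with $E(0)=0$.

Derivatives of $E$ at $0$ of order at least two are $O(\mathcal M^2+\mathcal M_w^2)$, because $N\ell^2\le1$ and the squared difference quotients of $\xi$ sum to $O(\mathcal M^2)$. For the first derivative, replace $(\lambda_i-\lambda_j)^{-1}$ by $(\zeta-\lambda_j)^{-1}$ when $\xi(\lambda_i)\ne0$ and $|\lambda_j-x|>3\ell$. This gives
\[
\partial_{v_1}E(0)=N(2m(\zeta)-\zeta)\sum_i\xi(\lambda_i)+O(\mathcal M^2),
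\]
and similarly for $v_2$. By Lemma~\ref{lem:local}, all these derivatives have bounded moments.

After the substitution, the denominators in $g'(z+v_1\ell)$ are the squares of $z-\lambda_j+v_1(\ell-\xi(\lambda_j))-v_2\xi_w(\lambda_j)$. Note that $|\ell-\xi(\lambda)|+|\xi_w(\lambda)|\lesssim|z-\lambda|$. So each derivative at $0$ of this factor is $O(N^{-1}\sum\gamma_j|z-\lambda_j|^{-2})$. As $\eta/|z-\lambda|\le\ell/|\zeta-\lambda|$, this is $O(1/(N\eta^2))$ in every $L^j$. The same applies at $w$.

Differentiating $k-1$ times in each variable gives $|\Ex[G_k(z)\overline{G_k(w)}]|\lesssim(hh_w)^{k-1}$. The argument with a single point gives $|\Ex[G_k(z)]|\lesssim h^{k-1}$.
\end{proof}

\section{Differential equations for the spectral measure}

\subsection{An exact identity}

Let $z,w$ be admissible. Write $x_j=(z-\lambda_j)^{-1}$, $y_j=(\bar w-\lambda_j)^{-1}$, $g_1=g(z)$ and $g_2=g(\bar w)$.

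\begin{lemma}\label{lem:identity}
Let $F(g_1,g_2)$ be rational and bounded, together with its partial derivatives $F_1,F_2$, on $\{\Im g_1\le0\le\Im g_2\}$. Let $Y(\lambda)$ be smooth and bounded, with bounded gradient. Then
\begin{multline*}
\theta\,\Ex[Yg'(z)F]+\frac1N\Ex\Big[F\sum_j\gamma_jx_j\partial_{\lambda_j}Y\Big]\\
=\Ex\Big[Y\Big(N(zg_1-1-g_1^2)F-g_1F_1-g_2F_2+\frac{(g_1-g_2)^2}{\bar w-z}F_2\Big)\Big].
\end{multline*}
\end{lemma}

\begin{proof}
Put $D_j=F-\partial_{\gamma_j}F=F-(x_jF_1+y_jF_2)/N$. Integration by parts in $\gamma_j$ alone shows that $\gamma_jD_j$ and $\gamma_j^2D_j$ have the same means as $\theta F$ and $(\theta+1)\gamma_jF$, respectively. Integrating by parts in $\lambda_j$ and using the first of these rules, we get
\[
\Ex\Big[\sum_j\partial_{\lambda_j}(\gamma_jx_jFY)\Big]=\Ex\Big[Y\Big(NF\sum_j\gamma_j(zx_j-1)-2\sum_{j\ne k}\frac{\gamma_j\gamma_kx_jD_k}{\lambda_j-\lambda_k}\Big)\Big].
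\]
By symmetrization, twice the last sum equals
\begin{multline*}
\sum_{j\ne k}\gamma_j\gamma_kx_jx_k\Big(F-\frac{\bar w-z}Ny_jy_kF_2\Big)\\
=N^2g_1^2F-N\frac{(g_1-g_2)^2}{\bar w-z}F_2-\sum_j\gamma_j^2\Big(x_j^2F-\frac{x_jy_j(x_j-y_j)}NF_2\Big).
\end{multline*}
Move the diagonal sum to the left-hand side. The coefficient of $Y$ there becomes $\sum_jx_j^2(\gamma_jF-\gamma_j^2D_j)$, which the second rule turns into $N\theta g'(z)F$. By the first rule, $F\sum_j\gamma_j$ may be replaced by $NF+g_1F_1+g_2F_2$. Division by $N$ completes the proof.
\end{proof}

We now change variables to
\begin{equation}\label{B}
B=\frac{g-a}{g-1/a},\qquad\text{so that}\qquad g-a=-\frac{\Delta B}{1-B},\quad\frac1{g-1/a}=\frac{B-1}\Delta.
\end{equation}
At admissible points $|B|\lesssim1$. Subscripts $1$ and $2$ refer to $z$ and $\bar w$. For $p,q\ge0$, let $c_{p,q}=\Ex[B_1^pB_2^q]$.

\begin{lemma}\label{lem:ode}
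The moments satisfy
\begin{equation}\label{ode}
\theta\,\partial_zc_{p,q}=\Lambda_{p,q}c_{p,q}+\sum_{1\le|j|\le2,\ |k|\le1}A^{p,q}_{j,k}c_{p+j,q+k},
\end{equation}
where
\[
\Lambda_{p,q}=pN\Delta_1+\frac{p(1-\theta)}{\Delta_1}-\frac{3p^2z}{\Delta_1^2}-\frac{2pq\Delta_2}{\Delta_1(\bar w-z)},
\]
and the $A^{p,q}_{j,k}$ are the remaining coefficients in \eqref{generator} below. No negative index occurs, and the equations with $q=0$ form a closed system.
\end{lemma}

\begin{proof}
With $\hat g=g-z/2$, we have $zg-1-g^2=\Delta^2/4-\hat g^2$ and
\[
\partial_g=-\frac{(1-B)^2}\Delta\partial_B,\quad\hat g\partial_g=\frac{1-B^2}2\partial_B,\quad\hat g^2\partial_g=-\frac{\Delta(1+B)^2}4\partial_B.
\]
We also have
\[
\frac{(g_1-g_2)^2}{\bar w-z}-g_2=\frac{(\hat g_1^2+\Delta_1^2/4)-2\hat g_1\hat g_2+(\hat g_2^2-\Delta_2^2/4)}{\bar w-z}-\hat g_1.
\]
Lemma~\ref{lem:identity} with $Y=1$ and $F=\partial_{g_1}(B_1^pB_2^q)$ therefore gives
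\begin{equation}\label{generator}
\theta\,\partial_zc_{p,q}=\Ex\big[pN\Delta_1B_1^pB_2^q+I_p(B_1)B_2^q+pqB_1^{p-1}B_2^{q-1}Q(B_1,B_2)\big],
\end{equation}
where
\begin{align*}
I_p(B)&=\theta pB^{p-1}\Big(\frac{(1-B)^2}{2\Delta}-\frac{z(1-B^2)}{2\Delta^2}\Big)-\Big(\frac z2\partial_g+\hat g\partial_g\Big)\partial_gB^p,\\
Q&=\frac1{\bar w-z}\Big(\frac{\Delta_1}{2\Delta_2}(1+B_1^2)(1-B_2)^2-\frac12(1-B_1^2)(1-B_2^2)\\
&\qquad\qquad\quad+\frac{\Delta_2}{\Delta_1}(1-B_1)^2B_2\Big)+\frac{(1-B_1^2)(1-B_2)^2}{2\Delta_2}.
\end{align*}
The first term of $I_p$ comes from differentiating $B$ in $z$ at fixed $g$. The coefficient of $B^p$ in $I_p$ is $p(1-\theta)/\Delta-3p^2z/\Delta^2$. The only monomial of $Q$ that has degree one in $B_1$ is $-2\Delta_2B_1B_2/(\Delta_1(\bar w-z))$. This proves \eqref{ode}.
\end{proof}

\subsection{Decay of the moments}\label{sec:decay}

An admissible point is called \emph{good} if $x\ge0$, $t\ge t_0$, $h\le Kt^{2/3}$ and, in case $\beta<2$, also $\eta\ge1/(KN)$. Here $t_0=t_0(K,\beta_*)$ is sufficiently large. At good points $\eta/\kappa=h/t$ is small, $x<2$, and $\kappa\asymp|\Delta|^2\asymp4-x^2$. After adjusting $K$ and $t_0$, estimates at good points with $x\ge2\eta$ again extend to discs of radius $\eta/2$.

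\begin{lemma}\label{lem:tail}
At admissible points with $|\Delta|\asymp\ph$, we have $|B|\le1+C\eta/\kappa$. If $z$ is good and $p\lesssim t^{1/3}$, then $\|B^p\|_{L^k}\lesssim(1+ph_-)^{-A}$ for all $k$ and $A$.
\end{lemma}

\begin{proof}
Let $B_0=(g-1/\bar a)/(g-1/a)$. Then $|B_0|\le1$. Since $1-|a|^2=\eta/\Im(1/a)$, also $|B-B_0|\lesssim\eta/\kappa$. This is the first claim.

For the second, note that $p\eta/\kappa\lesssim1$, so we may assume that $L=(ph_-)^{1/2}\ge1$. Let $\eta_1=p\eta/L$, so that $L\ell\le\eta_1\lesssim\kappa t^{-1/6}$. By Lemma~\ref{lem:local}, outside an event of probability $O(L^{-A})$ with $A$ arbitrary, $g(x+i\eta_1)$ is within bounded hyperbolic distance of $1/\bar a$ in the lower half-plane. By the Schwarz--Pick lemma, $g(z)$ is then within distance $\log(\eta_1/\eta)+C$ of $1/\bar a$. Hence $1-|B_0|\gtrsim L/p$ and $|B|^p\lesssim e^{-cL}$.
\end{proof}

We next remove the off-diagonal terms of \eqref{ode} to leading order. Write $X\prec Y$ for $|X|\lesssim(p+q)^CY$. Let $z$ run along a path on which the moments in question are bounded. Suppose that $\delta,\eps$ are positive functions on the path, with $1/(N\ph\delta)\lesssim\eps\lesssim1$. Suppose also that the coefficients continue holomorphically to the disc of radius $c\delta$ about $z$, and satisfy there
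\begin{equation}\label{coef}
|\Delta_1|\asymp\ph,\qquad\Lambda_{p,q}-pN\Delta_1\prec N\ph\eps,\qquad A^{p,q}_{j,k}\prec N\ph\eps.
\end{equation}
For $p\ge1$, write \eqref{ode} as $\theta c'=pN\Delta_1c+\mathcal Ac+b$. Here $b$ collects the terms containing some $c_{0,q}$; these moments do not depend on $z$. Define
\begin{gather*}
e^{(1)}=-\frac b{pN\Delta_1},\qquad e=e^{(1)}+\frac{(\theta\partial_z-\mathcal A)e^{(1)}}{pN\Delta_1},\qquad d=c-e,\\
D_{p,q}=d_{p,q}-\sum_{j,k:\ p+j\ge1}\frac{A^{p,q}_{j,k}}{jN\Delta_1}d_{p+j,q+k}.
\end{gather*}
By \eqref{coef} and Cauchy's estimate, $e^{(1)}\prec\eps$ and $e-e^{(1)}\prec\eps^2$. So $d$ solves the system without $b$, up to the error $(\theta\partial_z-\mathcal A)(e-e^{(1)})\prec N\ph\eps^3$. When we differentiate $D$, the terms of first order in $A$ cancel, which leaves
\begin{equation}\label{normal}
D_{p,q}-d_{p,q}\prec\eps d^*,\qquad\theta\,\partial_zD_{p,q}-\Lambda_{p,q}D_{p,q}\prec N\ph\eps^2(d^*+\eps).
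\end{equation}
Here $d^*$ is the largest $|d_{p',q'}|$ with $p'\ge1$, $|p'-p|\le4$ and $|q'-q|\le2$, where $q'=0$ if $q=0$. We use \eqref{normal} a bounded number of times, so restrictions such as $p\eta\lesssim\kappa$ pass to all indices involved.

\begin{lemma}\label{lem:gronwall}
Let $R>0$ be increasing on $[x_*,x_0]$, with $R(x_0)=1$ and $\int_{v<R\le2v}dx/\delta\lesssim1$ for all $v$. Let $b_0,\nu>0$ be constants with $\nu\ne b_0\mu$. Assume that
\[
|D(x_0)|\le1,\qquad|\theta D'-LD|\le R^\nu/\delta,\qquad\Re L\ge2b_0(\log R)'.
\]
If $\beta<2$, assume also that $\Re L\gtrsim1/\delta$. Then $|D|\lesssim R^{\min\{\nu,b_0\mu\}}$.
\end{lemma}

\begin{proof}
With $E(x,v)=\exp(-\tau\int_x^v\Re L)$, variation of constants gives
\[
|D(x)|\le E(x,x_0)+\tau\int_x^{x_0}E(x,v)R(v)^\nu\frac{dv}{\delta(v)}.
\]
If $\tau\le2$, use $E(x,v)\le(R(x)/R(v))^{b_0\mu}$ and sum over dyadic ranges of $R$. If $\tau>2$, this bound holds with the extra factor $\exp(-c\tau\int_x^v1/\delta)$, whose integral against $\tau\,dv/\delta$ is bounded.
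\end{proof}

\begin{lemma}\label{lem:one}
Let $z$ be good, $p\ge1$ and $p\eta\lesssim\kappa$. Then $c_{p,0}\prec t^{-\mu/2}$, and $c_{p,0}\prec t^{-5\mu/8}$ if $p\ge2$. Moreover, at every regular point,
\begin{equation}\label{mean}
|\Ex[g]-a|\lesssim\ph\,t^{-\mu/2}.
\end{equation}
\end{lemma}

\begin{proof}
Follow the segment from $z$ toward $2$, parametrized by the real part, up to the point $x_0$ where $t=t_0$. Its tangent is $1-i\varsigma$, with $\varsigma=\eta/(2-x)$ constant. Thus $p\eta\lesssim\kappa$ along it, and the moments are bounded by Lemma~\ref{lem:tail}. Condition \eqref{coef} holds with $\delta=\kappa$ and $\eps=1/t$.

Let $R$ be the multiple of $|\Delta|^{-3/2}$ with $R(x_0)=1$. Then $R\asymp t^{-1/2}$ and $(\log R)'\ge3x/(2(4-x^2))$. Since $N|\Delta|^2$ is large and $\Re\Delta\ge0$, the function $L=(1-i\varsigma)\Lambda_{p,0}$ satisfies
\[
\Re L\ge2p^2(\log R)'+\tfrac12N\varsigma\Im\Delta.
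\]
The first term is $\gtrsim1/\kappa$ where $x\ge1$. For $\beta<2$, the second is $\gtrsim1/\kappa$ where $x\le1$. By \eqref{normal}, $c_{p,0}-D_{p,0}\prec R^2$, and the equation for $D_{p,0}$ has error $\prec R^2/\delta$. Apply Lemma~\ref{lem:gronwall} with $b_0=1$, or with $b_0=5/4$ when $p\ge2$.

For \eqref{mean}, we may assume that $x\ge0$. If $z$ is not good, then $1/h\lesssim t^{-2/3}$ and Lemma~\ref{lem:local} suffices. Otherwise expand $g-a$ in \eqref{B} up to order $t^{1/3}$. The remainder is $O(\ph t^{-A})$ by Lemma~\ref{lem:tail}. A geometric mean of the bounds $p^Ct^{-5\mu/8}$ and $p^{-A}$ shows that the terms with $p\ge2$ sum to $O(\ph t^{-\mu/2-c})$.
\end{proof}

The following is the main estimate of this section. For good points with $x<y$, put
\[
\delta=y-x,\qquad r=\frac{\ph^{1/2}}{N\ph_w^{3/2}\delta},\qquad H=\max\{h_w,1\},\qquad\delta_0=K_0H\ell_w,
\]
where $K_0$ is a large constant, chosen before $t_0$.

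\begin{theorem}\label{thm:two}
Let $z,w$ be good, with $\eta\lesssim\eta_w$, $\delta\ge\delta_0$, and either $x\ge1/2$ or $y\le3/2$. For $p,q\ge1$ with $p\eta+q\eta_w\lesssim\kappa_w$,
\[
c_{p,q}-J\one_{\{p=q=1\}}\prec H^{-1/2}(Hr)^\mu.
\]
Here $J=-Q(0,0)/(N\Delta_1)$ is holomorphic and $O(r)$ on the disc of radius $c\delta$ about $z$. The exponent $\mu$ can be replaced by $\mu+c$ if $p\ge2$, or if $q\ge2$ and $\ph\asymp\ph_w$.
\end{theorem}

\begin{proof}
Fix $w$ and use the horizontal path from $z$ to $x_0+i\eta$, where $x_0=y-\delta_0$. Lemmas~\ref{lem:tail} and \ref{lem:one} apply along it. Also $\ph\gtrsim\ph_w$ and $\delta\lesssim\ph^2$, so \eqref{coef} holds with $\eps=1/(N\ph_w\delta)$. Put $\tilde\eps=N\ph\delta\eps^2$.

If $\ph\asymp\ph_w$, then $\eps\asymp\tilde\eps\asymp r\gtrsim1/t$. Otherwise $\delta\asymp\ph^2$, and
\[
\eps\asymp t^{-2/3}t_w^{-1/3},\qquad\tilde\eps\asymp t^{-1/3}t_w^{-2/3},\qquad r\asymp(tt_w)^{-1/2}.
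\]
In both cases, with $\mu_1=2/3+\min\{\mu,2/3\}>\mu$,
\begin{equation}\label{small}
\eps+(tt_w)^{-1/2}\lesssim r,\qquad\eps\lesssim\tilde\eps\lesssim r^{2/3},\qquad\eps\tilde\eps+\tilde\eps t^{-\mu/2}+\eps t_w^{-\mu/2}\lesssim r^{\mu_1}.
\end{equation}

Let $R$ be the multiple of $|\Delta_1|^{-3/2}|a_1-a_2|/|1-a_1a_2|$ with $R(x_0)=1$. We have $\bar w-z=(a_1-a_2)(1-a_1a_2)/(a_1a_2)$ and $|a_1-a_2|\asymp\ph$. It follows that $R\asymp Hr$, and that $(\log R)'=k_1+k_2$ with
\[
k_1=\Re\frac{-3z}{2\Delta_1^2}\asymp\frac x{\ph^2},\qquad k_2=\Re\frac{-\Delta_2}{\Delta_1(\bar w-z)}\asymp\frac{\ph_w}{\ph\delta}.
\]
For $k_2$ we used that $-\Delta_2/\Delta_1$ and $\bar w-z$ have small arguments when $t_0$ and $K_0$ are large. The assumption that $x\ge1/2$ or $y\le3/2$ gives $k_1+k_2\asymp1/\delta$. The first two terms of $\Lambda_{p,q}$ together have nonnegative real part, so
\begin{equation}\label{damping}
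\Re\Lambda_{p,q}\ge2p^2k_1+2pqk_2.
\end{equation}

Assume that $d_{p,q}\prec H^{-1/2}R^\nu$ on the path for $p,q\ge1$. This is true for $\nu=0$, because $|c_{p,q}|\lesssim\Ex[|B_2|]\lesssim H^{-1/2}$ and $\eps\lesssim1/H$. By Lemma~\ref{lem:one} and its proof, $d_{p,0}\prec t^{-\mu/2}$. Then \eqref{normal} and \eqref{small} give, with $\nu_1=\min\{\nu+2/3,\mu_1\}$,
\begin{equation}\label{boot}
D_{p,q}-d_{p,q}\prec H^{-1/2}R^{\nu_1},\qquad\theta\,\partial_zD_{p,q}-\Lambda_{p,q}D_{p,q}\prec H^{-1/2}R^{\nu_1}/\delta.
\end{equation}
By Lemma~\ref{lem:gronwall} with $b_0=1$, we may replace $\nu$ by $\min\{\nu_1,\mu\}$, after decreasing $\nu_1$ slightly if it equals $\mu$. In at most three steps we reach $\nu=\mu$, and then \eqref{boot} holds with $\nu_1=\mu_1$. In the two special cases of the statement, \eqref{damping} allows some $b_0>1$, and one more step improves the exponent.

Finally, for $q\ge1$ the moment $c_{0,0}$ enters $b_{p,q}$ only if $p=q=1$. Hence $e_{p,q}-J\one_{\{p=q=1\}}\prec\eps t_w^{-\mu/2}+\eps^2\lesssim r^{\mu_1}$, which completes the proof.
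\end{proof}

\section{Variance estimates}

Let $dA$ denote area measure, and let $\|u\|_\alpha^2=\int|u|^2|\eta|^{-\alpha}dA$. In this section $u$ is supported on admissible points. By symmetry and the triangle inequality, we may work in one of the two regions $\{0\le x\le1\}$ and $\{x\ge1\}$.

A \emph{layer} is a set on which $h$ lies in a given dyadic interval, and a \emph{shell} is one on which $t$ does. The intersection of a layer and a shell has measure $O(t/h)$ with respect to $dA/\eta^2$. For a random field $V$, put $I(u,V)=\int uV\,dA/\eta$. Its variance is at most $\|u\|_0^2$ times the norm of the kernel $\Cov(V(z),V(w))$ on $L^2(\operatorname{supp}u,dA/\eta^2)$. In particular,
\begin{equation}\label{trivial}
\Var[I(u,V)]\lesssim\|u\|_\alpha^2\int_{\operatorname{supp}u}\Var[V]\,\frac{dA}{\eta^2}.
\end{equation}

Consider the fields $V_0=\eta B'/(1-B)$ and $V_k=\eta^kg^{(k)}/\ph$ for $k\ge1$. At a good point, put $M=\lceil t^{1/3}\rceil$ and define, with $M$ held fixed in the differentiation,
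\[
\tilde V_0=\eta\sum_{p=1}^M\frac{(B^p)'}p,\qquad\tilde V_k=\frac{\eta^k}\ph\Big(a-\Delta\sum_{p=1}^MB^p\Big)^{(k)}.
\]
The variable $(1-B)^{-1}=(1/a-g)/\Delta$ is $O(1/h_-)$ in every $L^j$. This follows from Lemma~\ref{lem:local} and, for $h<1$, from $|g(z)-g(x+i\ell)|\le|\Im g(x+i\ell)|/h$. So Lemma~\ref{lem:tail} and Cauchy's estimate give, for every $A$,
\begin{equation}\label{trunc}
\|V_k-\tilde V_k\|_{L^2}\lesssim t^{-A}\qquad\text{if $z$ is good, $x\ge2\eta$ and $h\gtrsim t^{-1/6}$}.
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $z,w$ be good points of one layer, with $x\ge2\eta$ and $\delta\ge3\delta_0$. There are exponents $c,C,\nu$, independent of $k$, with the following properties.
\begin{itemize}
\item[\rm(i)] If $\mu>1$, then $\nu>1$ and $|\Cov(\tilde V_k(z),\tilde V_k(w))|\lesssim h_+^{-c}h_-^{-C}(h_+r)^\nu$.
\item[\rm(ii)] If $\mu<1$, then $\nu>\mu$, and for $z,w$ in one shell,
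\[
|\Cov(\tilde V_k(z),\tilde V_k(w))|\lesssim h_+^{-c}\big((h_+r)^\mu+h_-^{-C}(h_+r)^\nu\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Cauchy's formula on circles of radii $\eta/2$ and $\eta_w/2$, it suffices to sum the covariances $c_{p,q}-c_{p,0}c_{0,q}$ over $p\le M$ and $q\le M_w$. Theorem~\ref{thm:two} applies, because $\eta\lesssim\eta_w$ and $p\eta+q\eta_w\lesssim hN^{-2/3}\lesssim\kappa_w$. The term $J$ is differentiated at least once in $z$, so it contributes $O(r\eta/\delta)=O(hr^2)$.

Apart from $J$, each covariance is $\prec h_+^{-c}(h_+r)^\mu$, by Theorem~\ref{thm:two}, Lemma~\ref{lem:one} and \eqref{small}. Within one shell, the exponent exceeds $\mu$ unless $p=q=1$. By Lemma~\ref{lem:tail}, each covariance is also $O(((p+q)h_-)^{-A})$. For $(p,q)\ne(1,1)$, take a geometric mean of the two bounds with a small weight on the second. Then choose $A$ large and sum.
\end{proof}

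Let $\mathcal K_\nu$ be the kernel $(h_+r)^\nu\one_{\{\delta\ge3\delta_0\}}$ on the good points of a layer, extended symmetrically. On $L^2(dA/\eta^2)$,
\begin{equation}\label{schur}
\|\mathcal K_\nu\|\lesssim\frac1{h_-}\quad(\nu>1),\qquad\|\mathcal K_\mu\|_{\text{one shell}}\lesssim\frac{(\kappa/\eta)^\alpha}{h_-}\quad(\mu<1).
\end{equation}
Indeed, for pairs with $t\asymp t_w$ we have $r\asymp\ell/\delta$. The measure projects to $O(dx/(h\ell))$, and Schur's test applies. For the other pairs $r\asymp(tt_w)^{-1/2}$. When $\nu>1$, their Hilbert--Schmidt norm is at most $C\sum_t(t/h)(h_+/t)^\nu\lesssim1/h_-$, where $t\gtrsim h_+$ runs over dyadic values.

When $\mu<1$, we apply the kernel bounds below one shell at a time. On a shell, $(\kappa/\eta)^\alpha\|u\|_0^2\asymp\kappa^\alpha\|u\|_\alpha^2$, and $\sum_{\text{shells}}\kappa^{\alpha/2}\lesssim1$. So the shells can be added by the triangle inequality.

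\begin{lemma}\label{lem:fields}
If $u$ is supported on regular points, then $\Var[I(u,V_k)]\lesssim\|u\|_\alpha^2$ for $k=0,1$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:local} and Cauchy's estimate give $\Var[V_k]\lesssim1/h$. The integral of $h^{-1}dA/\eta^2$ is bounded on each of the sets $\{h>t^{2/3}\}$, $\{t<t_0\}$ and $\{x<2\eta\}$, so \eqref{trivial} handles them. Elsewhere, \eqref{trivial} and \eqref{trunc} allow us to replace $V_k$ by $\tilde V_k$.

In one layer, pairs with $\delta<3\delta_0$ contribute $O(h^{-1}\|u\|_0^2)$ by Schur's test. The other pairs contribute $O(h^{-c}\|u\|_\alpha^2)$ by Lemma~\ref{lem:kernel} and \eqref{schur}. The triangle inequality over the layers finishes the proof.
\end{proof}

\begin{lemma}\label{lem:below}
There is $k=k(\beta_*)\ge1$ such that, for $u$ supported on $\{h\le1\}$,
\[
\Var\Big[n\int u\,\eta^km^{(k)}dA\Big]\lesssim\tau\|u\|_\alpha^2.
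\]
\end{lemma}

\begin{proof}
It suffices to prove this on one layer, with an extra factor $h^{1/2}$. Let $W(z)=\sum_j\gamma_j\eta^2|z-\lambda_j|^{-2}$. By Lemma~\ref{lem:rho}, $\Ex[W]\lesssim h$.

First let $\beta\le2$. The variable in question is $S_n(f)$ for a function $f$ with $|f(\lambda)|\lesssim\int|u|\eta|z-\lambda|^{-2}dA$. The integral of $|z-\lambda|^{-2}$ over the layer is $O(1)$. To see this, note that the points with $|z-\lambda|\le c\kappa$ have comparable heights, while the rest contribute $O(\int dA/\kappa^2)=O(h)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:poisson} now give
\[
\Var[S_n(f)]\lesssim\tau\int|u|^2\Ex[W]\,dA\lesssim\tau h\|u\|_0^2.
\]

Now let $\beta>2$. The variable equals $\tau\Ex[I(u,G_k)|\lambda]$ and $\tau\asymp1$, so it suffices to treat $G_k=hV_k$. We have $|G_k|\lesssim W\le W_*$, where $W_*=W(x+i\ell)$ has bounded moments. Call a pair near if $|x-y|\le3K_0(\ell+\ell_w)$. The integral of $W(w)\,dA/\eta_w^2$ over the points of the layer near $z$ is $O(W_*)$. By Schur's test, the covariance kernel restricted to near pairs has norm at most
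\[
C\sup_z\big(\Ex[WW_*]+\Ex[W]\Ex[W_*]\big)\lesssim\sup_z\big(\Ex[W]\Ex[W_*^3]\big)^{1/2}+h\lesssim h^{1/2}.
\]
For all other pairs, Lemma~\ref{lem:smooth} bounds the covariance by $Ch^{2k-2}$.

The part of the layer where $t\le t_0h^{-6}$ or $x<2\eta$ has measure $O(h^{-7})$. On it, the two bounds above suffice once $k\ge5$. On the remaining part, replace $G_k$ by $h\tilde V_k$. By \eqref{trunc} and \eqref{trivial}, this changes the integral and the covariances by arbitrarily high powers of $h$. For pairs that are not near, we may now also use Lemma~\ref{lem:kernel}. Given $\nu'<\nu$, we have for large $k$,
\[
\min\{h^{2-C}r^\nu,h^{2k-2}\}\le h^2r^{\nu'}.
\]
Take $\nu'>1$ if $\mu>1$, and $\nu'=\mu$ if $\mu<1$. By \eqref{schur}, these pairs contribute $O(h\|u\|_\alpha^2)$.
\end{proof}

\begin{lemma}\label{lem:above}
If $u$ is supported on regular points, then $\Var[n\int um\,dA]\lesssim\tau\|u\|_\alpha^2$.
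\end{lemma}

\begin{proof}
Let $\|u\|_\alpha=1$, $Z=n\int um\,dA$ and $Y=\bar Z-\Ex[\bar Z]$. Then $\partial_{\lambda_j}Y=\int\bar u(w)y_j^2\,dA(w)$. Apply Lemma~\ref{lem:identity} with $F=1/(g(z)-1/a)$, for which $(zg-1-g^2)F=a-g$. Multiplying by $\tau u(z)$ and integrating, we obtain
\begin{multline}\label{three}
\Var[Z]=-\Ex\Big[Y\int ug'F\,dA\Big]+\tau\Ex\Big[Y\int ugF^2dA\Big]\\
-\tau\iint u(z)\bar u(w)\,\Ex\Big[F\Big(\frac{g(z)-g(\bar w)}{(\bar w-z)^2}+\frac{g'(\bar w)}{\bar w-z}\Big)\Big]dA(z)\,dA(w).
\end{multline}
We show that the first two terms are $O((\tau\Var[Z])^{1/2})$ and that the third is $O(\tau)$. This proves the lemma. Note that $|F|\lesssim1/\ph$, and that $\Var[F^j]\lesssim\kappa^{-j}/h$ for $j=1,2$. Also, summing over dyadic $t$,
\begin{equation}\label{finite}
\int_{\text{regular}}\frac{dA}{h\kappa^2}\lesssim\sum_t\frac{\log(2t)}t\lesssim1.
\end{equation}

\emph{The first term.} By \eqref{B}, $g'F=\Delta'/\Delta+V_0/\eta+F/(a\Delta)$. The first summand is deterministic, the second is covered by Lemma~\ref{lem:fields}, and the third by \eqref{trivial} and \eqref{finite}.

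\emph{The second term.} We have $gF^2=F+F^2/a$, and $Y$ depends only on $\lambda$. By \eqref{trivial} and \eqref{finite}, it suffices to show that $\Var[\Ex[F^j|\lambda]]\lesssim\theta\kappa^{-j}/h$ for $j=1,2$. This is clear for $\beta\ge2$. For $\beta<2$, use
\[
F^j=i^j\int_0^\infty v^{j-1}e^{iv/a}e^{-ivg}dv,\qquad\Ex[e^{-ivg}|\lambda]=\exp\Big(-\theta\sum_l\log\Big(1+\frac{ivx_l}N\Big)\Big).
\]
The logarithms have nonnegative real part and modulus at most $v|x_l|/N$. The exponential is $1$-Lipschitz on the left half-plane. So by Lemma~\ref{lem:poisson}, the last expression has variance $O(\theta v^2\kappa/h)$. Since $|e^{iv/a}|\le e^{-c\ph v}$, the claim follows.

\emph{The third term.} Split $g'(\bar w)$ into $a'(\bar w)$, the remainder of its mean, and its centered part. For $x,y\ge0$ we have $|a-1|\lesssim\ph$, $|a'|\lesssim1/\ph$ and $|z-\bar w|\lesssim\kappa+\kappa_w$. Hence the terms containing $g(z)-g(\bar w)$ and $a'(\bar w)$ give a kernel bounded by
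\[
C\Big(\frac\ph{\ph_w}+\frac{\ph_w}\ph\Big)\frac1{|z-\bar w|^2}.
\]
This kernel is bounded on $L^2(dA)$, by Schur's test with the function $\eta^{-3/4}$. Indeed, shells with $\kappa_w\asymp\kappa$ contribute $O(\eta^{-3/4})$. On the other shells $|z-\bar w|\gtrsim\kappa+\kappa_w$, and together they contribute $O(\kappa^{-3/4})$.

By \eqref{mean}, the remainder of the mean gives a kernel of size $\ph_wt_w^{-\mu/2}/(\ph\eta_w|z-\bar w|)$. We estimate its Hilbert--Schmidt norm with the weight $(\eta\eta_w)^\alpha$. Splitting into shells as above,
\[
\int\frac{\eta^\alpha\,dA(z)}{\kappa|z-\bar w|^2}\lesssim\kappa_w^{\alpha-1},
\]
with an extra factor $\log(2t_w)$ if $\alpha=0$. After integration in $w$, the squared norm is at most $C\sum_{\text{shells}}\kappa^{2\alpha}$ if $\mu<1$, and at most $C\sum_{\text{shells}}t^{1-\mu}\log(2t)$ if $\mu>1$. Both sums are bounded.

For the centered part, fix $z$ and apply Lemma~\ref{lem:fields} to the integral in $w$. The double integral is then at most a constant times
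\[
\int\frac{|u(z)|}{\sqrt{h\kappa}}\Big(\int\frac{|u(w)|^2\eta_w^{-\alpha}\kappa_w}{|z-\bar w|^2}dA(w)\Big)^{1/2}dA(z)\lesssim\sup_w\Big(\int\frac{\kappa_w\,dA(z)}{h\kappa|z-\bar w|^2}\Big)^{1/2}.
\]
In the last integral, shells with $\kappa\asymp\kappa_w$ contribute $O(\int_{c\ell}^\infty\ell\eta^{-2}d\eta)=O(1)$. The other shells are controlled by \eqref{finite}.
\end{proof}

\section{Test functions in Sobolev spaces}

\subsection{The central limit theorem}

Here $s=s(\beta_*)$. Write $f_u(\lambda)=\int u(z)(z-\lambda)^{-1}dA$, so that $S_n(f_u)=n\int um\,dA$.

\begin{lemma}\label{lem:rep}
Let $f\in C_c^\infty(-3,3)$ with $\|f\|_{H^s}\le1$. Then $f=f_u+l+e$, where
\begin{itemize}
\item[\rm(i)] $u$ is supported on admissible points and their conjugates, and $\|u\|_\alpha\lesssim1$;
\item[\rm(ii)] $l$ is affine with bounded coefficients;
\item[\rm(iii)] $e=0$ on $(-2,2)$, and $\int_{2<|x|<2+v}|e|^4dx\lesssim v(1+v)^C$ for all $v>0$.
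\end{itemize}
\end{lemma}

\begin{proof}
Extend $f$ to both half-planes by its Poisson integral. Multiply by a smooth cutoff that equals $1$ near $[-3,3]$ and is supported in $[-4,4]\times[-1,1]$, and call the result $\tilde f$. Then $f=f_{u_0}$ with $u_0=-\bar\partial\tilde f/\pi$. Since $2s=1+\alpha$, Plancherel's theorem gives $\|u_0\|_\alpha\lesssim1$.

We have to remove the restriction $u_+$ of $u_0$ to the sector $x>2+|\eta|$; the sector at $-2$ is treated in the same way. Define $u_*(2+i\zeta)=iu_+(2+\zeta)$. This function is supported on admissible points, and $\|u_*\|_\alpha\lesssim1$. The difference $d=f_{u_+}-f_{u_*}$ is
\[
d(2+\omega)=(i-1)\,\omega\int\frac{u_+(2+\zeta)}{(\zeta-\omega)(i\zeta-\omega)}dA(\zeta).
\]
It is holomorphic for $|\arg(-\omega)|<\pi/8$, where the denominator has modulus $\asymp(|\zeta|+|\omega|)^2$.

Put $d_0(z)=d(z)-d(-2)(2-z)/4$. Choose a cutoff $\chi$ supported in a thin rhombus with vertices $\pm2$, equal to $1$ on a thinner such rhombus, and with $|\nabla\chi|\lesssim1/|z^2-4|$. Then $d_0=f_{u_1}$ on $(-2,2)$, where $u_1=-d_0\bar\partial\chi/\pi$. The kernel $(|\zeta|/|\omega|)^{\alpha/2}(|\zeta|+|\omega|)^{-2}$ is bounded on $L^2(dA)$, by Schur's test with $|\zeta|^{-1}$. Hence $\|u_1\|_\alpha\lesssim1$. Replacing $u_+$ by $u_*+u_1$ gives (i), (ii) and the vanishing of $e$.

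The gradient of $f_u$ in the plane has $L^2$ norm $O(\|u\|_0)$. So its trace on $\R$ has bounded $H^{1/2}$ seminorm. The Sobolev--Poincar\'e inequality on intervals around $\pm2$ now gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be as in Lemma~\ref{lem:rep}. We bound the variances of the three parts by $C\tau$. For $l$, this follows from $\Var[\sum\lambda_j]=\tau$.

For $f_u$, conjugation reduces the problem to the upper half-plane. By Lemma~\ref{lem:above}, we may assume that $u$ is supported on $\{h<1\}$. Let $\eta_0(x)\asymp\ell(x)$ be the height at which $h=1$, and let $k$ be as in Lemma~\ref{lem:below}. Taylor's formula gives
\begin{multline*}
m(x+i\eta)=\sum_{j<k}\frac{(i\eta-i\eta_0)^j}{j!}m^{(j)}(x+i\eta_0)\\
+\frac{(-i)^k}{(k-1)!}\int_\eta^{\eta_0}(v-\eta)^{k-1}m^{(k)}(x+iv)\,dv.
\end{multline*}
By Cauchy's formula, the sum is an area integral of $m$ over the disc of radius $\eta_0/2$ about $x+i\eta_0$, with kernel $O(\eta_0^{-2})$. Thus
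\[
\int um\,dA=\int u_1m\,dA+\int u_2\eta^km^{(k)}dA.
\]
Here $u_1$ is supported on regular points and is bounded by local averages of $|u|$. The function $u_2$ is supported on admissible points with $h\le1$, and $|u_2(x+iv)|\le v^{-1}\int_0^v|u(x+i\eta)|d\eta$. By the Cauchy--Schwarz and Hardy inequalities, $\|u_1\|_\alpha+\|u_2\|_\alpha\lesssim1$. Lemmas~\ref{lem:below} and \ref{lem:above} give $\Var[S_n(f_u)]\lesssim\tau$.

For $e$, divide $\{|x|>2\}$ into the set $\{|x|-2\le N^{-2/3}\}$ and the sets $\{v/2<|x|-2\le v\}$, where $v=2^jN^{-2/3}$. If $\beta\le2$, Lemmas~\ref{lem:rho} and \ref{lem:poisson} give
\[
\Var[S_n(e)]\lesssim\sum_vnv^{3/2}(1+v)^Ce^{-cNv^{3/2}}\lesssim\tau.
\]
If $\beta>2$, let $X$ be the number of particles in one such set $I$. Then $\|X\|_{L^3}\lesssim Nv^{3/2}$, by Lemma~\ref{lem:local} at $\pm2+iv$ when $v\le1$, and by $X\le n$ otherwise. H\"older's inequality gives
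\[
\Ex[|S_n(e\one_I)|^2]\le\Big(\Ex[X^3]\int_I|e|^4\rho\Big)^{1/2}\lesssim(Nv^{3/2})^Ce^{-cNv^{3/2}}.
\]
The square roots of these bounds are summable, so again $\Var[S_n(e)]\lesssim\tau$.

For fixed $n$ and $\beta$, the map $f\mapsto S_n(f)$ is continuous from $L^2(\R)$ to $L^2(\Prob)$. So (i) extends to all $f\in H^s$ with support in $(-3,3)$. Next suppose that $f$ vanishes on a fixed neighborhood of $[-2,2]$. Use Lemma~\ref{lem:poisson} if $\beta\le2$, and $\Var[S_n(f)]\le n\int f^2\rho$ with $n\le N$ if $\beta>2$. Then Lemma~\ref{lem:rho} yields
\begin{equation}\label{outside}
\beta\Var[S_n(f)]\lesssim N^2\int f(x)^2|x|e^{-cNx^2}dx.
\end{equation}
A smooth partition of unity completes the proof of (i).

Under the assumptions of (ii), the right-hand side of \eqref{outside} tends to zero as $N\to\infty$. So we may assume that $f\in H^s(\R)$. For $f\in C_c^\infty$, the convergence \eqref{CLT} is the theorem of \cite{Tr} quoted in the introduction. Together with (i), it gives $\sigma_f\lesssim\|f\|_{H^s}$, and this inequality extends to $H^s$ by Fatou's lemma. Take $f_j\in C_c^\infty$ converging to $f$ in $H^s$. Then $\sigma_{f_j}\to\sigma_f$, and $\beta\Var[S_n(f-f_j)]\to0$ uniformly in $n$. This proves (ii).
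\end{proof}

\subsection{Optimality}

The first lemma shows that the leading term in Theorem~\ref{thm:two} does not vanish.

\begin{lemma}\label{lem:lower}
Fix $\beta=\beta_*>4$, so that $\mu=2\tau<1$. There is a constant $T$ with the following property. Let $w=y+i/N$ be the good point with $t_w=T$. Then $|c_{1,1}|\gtrsim n^{-\tau}$ at $z=x+i/N$, for all $x\in[1/2,1]$ and all large $n$.
\end{lemma}

\begin{proof}
First let $w=y+i/N$ vary so that $t_w\to\infty$ and $\ph_w\to0$. Take $z=w-\omega\ell_w$ with $\omega>0$. In this limit $\Delta_1/\ph_w\to i$ and $\Delta_2/\Delta_1\to-1$. Also $\ell_wI_p\to0$ and $\ell_wQ\to-(1-B_1B_2)^2/\omega$ coefficientwise. By \eqref{generator}, the functions $\omega\mapsto c_{p,p}$ are locally equicontinuous. Their subsequential limits satisfy $C_0=1$, $|C_p|\le1$ and
\[
\theta C_p'=-ipC_p+\frac{p^2}\omega(C_{p+1}-2C_p+C_{p-1}).
\]
Integration from $\omega=0$ gives, for $p\ge1$,
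\[
C_p(\omega)=\Ex\big[e^{-i\tau p\omega(1-U_p)}C_{p\pm1}(U_p\omega)\big],
\]
where $\Prob(U_p\le v)=v^{2\tau p^2}$ on $[0,1]$ and the sign is an independent fair coin. Iterate this formula until the simple random walk in $p$ hits zero, which happens almost surely. It follows that the limit is unique, and that $C_1(\omega)=\Ex[e^{-i\tau\omega\xi}]$ for a real random variable $\xi$.

If the first step is downward, then $\xi=1-U_1$. By Esseen's concentration inequality,
\[
v^\mu/2\le\Prob(|\xi-1|\le v)\lesssim v\int_0^{1/v}|C_1(\omega)|\,d\omega,\qquad0<v<1.
\]
Since $\mu<1$, this forces $\limsup_{\omega\to\infty}\omega^\mu|C_1(\omega)|>0$.

Now return to the proof of Theorem~\ref{thm:two}, with $H=1$. On the line $\eta=1/N$, the real part of $N\Delta_1+(1-\theta)/\Delta_1$ is $O(x/\ph)$, which has bounded integral. Hence $\theta E'=\Lambda_{1,1}E$ has a solution with $|E|\asymp r^\mu$. By \eqref{boot}, $|(D_{1,1}/E)'|\lesssim r^{\mu_1-\mu}/\delta$. Also $|D_{1,1}-c_{1,1}|\lesssim r$. Integrating from $y-\omega\ell_w$, where $r\asymp1/\omega$, we get for $x\in[1/2,1]$,
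\[
r^{-\mu}|c_{1,1}(x+i/N)|\ge c\,\omega^\mu|c_{1,1}(w-\omega\ell_w)|-C\omega^{-c}.
\]
The constants do not depend on $\omega$ or $t_w$, as long as $K_0\le\omega\le ct_w$. Choose a large $\omega$ along the above $\limsup$, and then choose $t_w=T$ large. For large $n$ the right-hand side is bounded below by a positive constant. Since $r\asymp n^{-1/2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\mathcal H$ be the space of $H^s$ functions supported in $[-3/2,3/2]$. Suppose that $\{\bar S_n(f)\}$ is tight for every $f\in\mathcal H$. The Banach--Steinhaus theorem, applied to the continuous linear maps $\bar S_n\colon\mathcal H\to L^0(\Prob)$, shows that
\begin{equation}\label{tight}
\{\bar S_n(f):n\ge1,\ f\in\mathcal H,\ \|f\|_{H^s}\le1\}\quad\text{is tight}.
\end{equation}
We derive a contradiction in each case.

\emph{The case $s<1/2$.} By \eqref{tight} and \eqref{CLT}, $\sigma_f\lesssim\|f\|_{H^s}$ for smooth $f\in\mathcal H$. This is false, because $\sigma_f$ dominates the $H^{1/2}$ seminorm on $[-2,2]$.

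\emph{The case $\beta>4$ and $s<1-\tau$.} Let $z,w$ be as in Lemma~\ref{lem:lower}. Expand $g-a$ in powers of $B$, as in the proof of \eqref{mean}. By Lemma~\ref{lem:one} and Theorem~\ref{thm:two},
\[
\Ex[g]-a=-\Delta c_{1,0}+O(n^{-\tau-c}),\qquad\Ex[(g-a)B_2]=-\Delta c_{1,1}+O(n^{-\tau-c}).
\]
Let $X_1=B_2-\Ex[B_2]$ and $X_2=\sum_j\lambda_j$. Both are centered and bounded in $L^4$. Integration by parts gives $\Ex[gX_2]=-\Ex[g']/N$. Differentiate the first expansion by Cauchy's formula, and use $\partial_zc_{1,0}=n\Delta c_{1,0}+O(1)$, which follows from \eqref{ode}. We obtain
\[
\Ex[gX_1]=-\Delta(c_{1,1}-c_{1,0}c_{0,1})+o(n^{-\tau}),\qquad\Ex[gX_2]=\tau\Delta^2c_{1,0}+o(n^{-\tau}).
\]
By Lemma~\ref{lem:lower}, $|\Ex[gX_1]|+|\Ex[gX_2]|\gtrsim n^{-\tau}$ for all $x\in[1/2,1]$. So for each large $n$ there are $X\in\{X_1,X_2\}$ and a function $v$ with $|v|\le1$ such that
\[
\Big|\Ex\Big[X\,\tau\sum_j\gamma_jf_n(\lambda_j)\Big]\Big|\gtrsim n^{1-\tau},\qquad f_n(\lambda)=\int_{1/2}^1\frac{v(x)\,dx}{x+i/N-\lambda}.
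\]

By Plancherel's theorem, $\|f_n\|_{H^b}\lesssim n^b$ for every $b\ge0$. Since $\rho\lesssim n$, the variable $\tau\sum\gamma_jf_n(\lambda_j)$ differs from $S_n(f_n)$ by $O(\sqrt n)=o(n^{1-\tau})$ in $L^2$. Therefore $Z_n=n^{\tau-1}\bar S_n(f_n)$ satisfies $|\Ex[XZ_n]|\gtrsim1$. By Theorem~\ref{thm:main}(i), $Z_n$ is bounded in $L^2$. Hence $XZ_n$ is uniformly integrable, and $Z_n$ cannot tend to zero in probability.

On the other hand, a smooth cutoff splits $f_n$ into a function bounded in $H^1$ and a function supported in $[-3/2,3/2]$ with $H^s$ norm $O(n^s)$. Apply Theorem~\ref{thm:main}(i) to the first, and \eqref{tight} to the real and imaginary parts of the second. Since $s<1-\tau$, this shows that $Z_n\to0$ in probability, a contradiction.

\emph{The case $\beta=4$ and $s=1/2$.} We use the classical bulk limit of the Gaussian symplectic ensemble \cite{Me,Fo}. The point process $\{n\lambda_j/\pi\}$ converges, together with its correlation functions, to a stationary Pfaffian process. Up to signs, the entries of its $2\times2$ kernel are $S(x)=\sin(2\pi x)/(2\pi x)$ off the diagonal, and $S'(x)$ and $\int_0^xS$ on the diagonal. With $\hat\psi(k)=\int\psi(x)e^{-2\pi ikx}dx$, its linear statistics have variance $\int|\hat\psi|^2\Sigma\,dk$, where $\Sigma\ge0$ and
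\[
\Sigma(k)=\frac{|k|}2-\frac{|k|}4\log\big|1-|k|\big|,\qquad|k|\le2.
\]

Fix a nonzero real $\chi\in C_c^\infty(0,1)$ and a large $L$. Put $\psi(x)=\chi(x/L)\cos(2\pi x)$. Let $X_j$ be the centered statistic of $\psi(\cdot-jL)$ for the limiting process. Then $\Ex[X_j^2]\gtrsim L\log L$.

As two clusters of points move apart, the block of the Pfaffian linking them tends to a matrix of rank one. The expansion of the Pfaffian involves only minors of this block of even order, so the correlation functions factorize in the limit. Thus $\Cov(X_0^2,X_j^2)\to0$, and $M^{-1}\sum_{j\le M}X_j^2\to\Ex[X_0^2]$ in probability.

Apply the Paley--Zygmund inequality to independent random signs, conditionally on the $X_j$. For large $M$, it yields deterministic signs $\epsilon_j$ with
\[
\Prob\Big(\Big|\sum_{j\le M}\epsilon_jX_j\Big|^2>cML\log L\Big)\ge\frac1{20}.
\]
Let $f_n(\lambda)=\sum_{j\le M}\epsilon_j\psi(n\lambda/\pi-jL)$. The $H^{1/2}$ seminorm is invariant under dilation. So for large $n$ we have $f_n\in\mathcal H$ and $\|f_n\|_{H^{1/2}}^2\lesssim ML$. Moreover $\bar S_n(f_n)\dto\sum\epsilon_jX_j$. As $L$ is arbitrary, this contradicts \eqref{tight}.
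\end{proof}

\section{Concluding remark}

Two questions are not settled here.
\begin{itemize}
\item[(i)] For unbounded sequences $\beta$, we do not weaken the $C^1$ assumption of \cite{Tr}. Since $s(\beta)\to1$ as $\beta\to\infty$, Theorem~\ref{thm:sharp} shows that no space $H^s$ with $s<1$ works throughout the regime $n\beta\to\infty$.
\item[(ii)] For $\beta=4$, our result is sharp on the Sobolev scale only. The circular case \cite{JM} suggests that the exact condition is $\int|\hat f(k)|^2|k|\log(2+|k|)\,dk<\infty$.
\end{itemize}

\end{document}
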